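\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{lem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\db}{\bar\partial}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Large deviations for a quantum particle in a random potential]{Quenched large deviations for a quantum particle in a random potential}
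\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact exponential size of the tails of a wave packet evolving under the Anderson Hamiltonian on $\Zd$, in every dimension and at every strength of the disorder. Almost surely, the largest amplitude seen at the site $x$ up to time $t$ has a deterministic exponential rate, which depends on $x/t$. It follows that the time-averaged distribution of the position satisfies a full quenched large deviations principle. The rate function is a mountain pass value of the Lyapunov exponents at complex energies. Unlike the rate function of a random walk in a random potential, it need not be convex.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and overview of the results}

This paper concerns the solution $\psi_t=e^{-itH}\delta_0$ of the Schr\"odinger equation
\begin{equation}\label{e.schr}
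i\partial_t\psi_t=H\psi_t\quad\mbox{on }\Zd,\qquad (H\psi)(x):=\sum_{|x'-x|=1}\psi(x')+V(x)\psi(x),
\end{equation}
where the potential $V$ is random and does not depend on time. The number $|\psi_t(x)|^2$ is the probability of finding at $x$ a particle released from the origin. We ask how unlikely it is, in a typical potential, for the particle to have traveled with a given velocity $v$.

For a classical particle the answer has been known since the 1990s. Sznitman~\cite{Sz} and Zerner~\cite{Z} proved quenched large deviations principles (LDPs) for Brownian motion and random walk in a random potential. They first showed that the Green function at each energy below the spectrum decays according to a deterministic norm, the \emph{Lyapunov exponent}. The rate function is a Legendre transform of these norms in the energy. Armstrong and Tran~\cite{AT} carried out this two-stage scheme for general diffusions in ergodic media, with a comparison argument as the second stage. All of these proofs rest on the positivity of the heat kernel.

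The quantum question goes back to Lieb and Robinson~\cite{LR}, whose theorem bounds the rate of decay along each sufficiently fast ray $x=tv$. In the physics literature the exact rate is called a \emph{velocity-dependent Lyapunov exponent}, and its existence is a working hypothesis~\cite{KHN}. For~\eqref{e.schr}, exponential upper bounds follow from the Combes--Thomas estimate or from dynamical localization~\cite{AWb}. To our knowledge, matching upper and lower bounds have not been proved in any dimension. The difficulty is that $\psi_t(x)$ is an oscillatory sum, and a lower bound must rule out cancellations on an exponential scale.

We prove such matching bounds for the running maximum and the time average of $|\psi_t(x)|^2$. No assumption is made about localization. The first stage is a shape theorem for the Green function $G(0,x;z)$ at complex energies $z$. Since $\psi_t(x)$ is a contour integral of $G(0,x;z)e^{-itz}$, optimizing over contours then gives an upper bound.

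The main work is to show that this bound is attained. If the amplitude were smaller, so would be the integrals of $Ge^{-itz}$ against a large class of holomorphic multipliers. By resampling, the same would hold for the derivatives of $G$ with respect to the potential, which are sums of products of Green functions. A division theorem shows that these products generate \emph{all} holomorphic functions of about the same size as $G$. Among those, we construct one whose integral is as large as the best contour allows.

\subsection{The main result}

Throughout, $d\ge1$ and
\begin{equation}\label{e.hyp}
\mbox{the $V(x)$ are i.i.d., with a bounded density supported in $[-\lambda,\lambda]$.}
\end{equation}
Here $\lambda>0$ is arbitrary. For $z$ in the upper half-plane $\C_+$, set
\[
G(x,y;z):=\langle\delta_x,(H-z)^{-1}\delta_y\rangle,\qquad
\gamma_z(x):=-\lim_{n\to\infty}\frac1n\,\E\log|G(0,nx;z)|.
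\]
We show in Section~\ref{s.shape} that the limit exists and extends to a norm on $\Rd$. A \emph{contour} is a polygonal curve in $\C_+$, running from left to right, which coincides with a horizontal line outside a bounded set. For $v\in\Rd$ and $\tau>0$, define
\begin{equation}\label{e.J}
J(v,\tau):=\sup_{\text{contours }\Gamma}\ \inf_{z\in\Gamma}\big(\gamma_z(v)-\tau\Im z\big).
\end{equation}
Finally, let $\psi_t^*(x):=\max_{0\le s\le t}|\psi_s(x)|$.

\begin{thm}\label{t.main}
Assume~\eqref{e.hyp}. Then $J$ is finite, nonnegative and continuous, and
\[
\P\left[\forall R>0,\ \lim_{t\to\infty}\ \max_{|x|\le Rt}\left|\frac1t\log\psi_t^*(x)+J\Big(\frac xt,1\Big)\right|=0\right]=1.
\]
\end{thm}

For free fermions with one-particle Hamiltonian $H$, the anticommutator $\{c_x(s),c_0^*\}$ has norm $|\psi_s(x)|$. Theorem~\ref{t.main} therefore gives the optimal exponent in a Lieb--Robinson bound which holds for all times up to $t$.

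\subsection{A quenched LDP for the position of the particle}

Define probability measures on $\Rd$ by
\[
\nu_t(A):=\sum_{x\in tA}|\psi_t(x)|^2,\qquad \mu_t(A):=\frac1t\int_0^t\sum_{x\in tA}|\psi_s(x)|^2\,ds .
\]
The time average $\mu_t$ is the usual setting for lower bounds in quantum dynamics. Set $I(v):=2J(v,1)$. By Lemma~\ref{l.J} below, $I$ grows superlinearly and $I(rv)\ge rI(v)$ for $r\geq1$.

\begin{cor}\label{c.ldp}
Assume~\eqref{e.hyp}. The following hold almost surely.
\begin{enumerate}
\item[(i)] For every closed $F\subseteq\Rd$ and every open $U\subseteq\Rd$,
\[
\limsup_{t\to\infty}\frac1t\log\mu_t(F)\le-\inf_FI,\qquad
\liminf_{t\to\infty}\frac1t\log\mu_t(U)\ge-\inf_UI .
\]
\item[(ii)] The upper bound holds also for $\nu_t$. Moreover, $\liminf_{t\to\infty} t^{-1}\log\nu_t(U)\ge-I(v)$ for every $v\in U$ such that $I(rv)>rI(v)$ for all $r>1$.
\end{enumerate}
\end{cor}

The velocities allowed in (ii) form an unbounded subset of every ray. Beyond each of the remaining velocities, $I$ is linear on a piece of the ray. There we prove the lower bound only for the time average, and the fixed-time bound is left open. We also make no claim about the zero set of $I$.

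Formula~\eqref{e.J} cannot be replaced by a Legendre transform, and the LDP is out of reach of the G\"artner--Ellis theorem, because of the following fact.

\begin{thm}\label{t.nonconvex}
In every dimension there is a potential satisfying~\eqref{e.hyp} for which $I$ is not convex.
\end{thm}

The closest earlier results on quantum dynamics are of three kinds. For translation invariant dynamics, Sunada and Tate~\cite{ST} obtained large deviation asymptotics for walks on the line, and Cedzich, Joye, Werner and Werner~\cite{CJWW} proved general exponential tail bounds. For quantum walks whose randomness is refreshed in time, Joye~\cite{Jo} and Hamza and Joye~\cite{HJ} studied large deviations of the averaged distribution. For static potentials in one dimension, Damanik and Tcheremchantsev~\cite{DT1,DT2} bounded the tails of $\psi_t$ from above by transfer matrices at complex energies. Our upper bound, which is the easy half of Theorem~\ref{t.main}, uses contour integration as in~\cite{DT2}.

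Several other tools are borrowed. Averaging over a few values of the potential is the basic device of Aizenman and Molchanov~\cite{AM}. Supermultiplicativity of Green functions was used by Aizenman and Warzel~\cite{AW} on trees, where the Green function factorizes exactly. The block argument in Section~\ref{s.shape} is of a type familiar from first-passage percolation~\cite{K}. The division lemma in Section~\ref{s.lower} is H\"ormander's Koszul complex argument~\cite{H1}.

\subsection{Conventions}
We write $|x|$ for the $\ell^1$ norm, $\square_r(x)$ for the closed $\ell^\infty$ ball of radius $r$ about $x$, and $K:=2d+\lambda$, so that $\|H\|\le K$. With $\delta(z):=\dist(z,[-K,K])$, we have the Combes--Thomas estimate~\cite{CT}
\begin{equation}\label{e.CT}
|G(x,y;z)|\le\frac2{\delta(z)}\Big(1+\frac{\delta(z)}{4d}\Big)^{-|x-y|}.
\end{equation}
It holds because conjugation by $e^{\alpha|\cdot-y|}$ changes $H$ by at most $2d(e^\alpha-1)$ in norm. Constants $C,c>0$ may change from line to line.

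\subsection{Outline of the paper}
Section~\ref{s.shape} contains the shape theorem. In Section~\ref{s.rate} we study $J$ and prove the upper bound. Section~\ref{s.contour} relates contour integrals to $\psi^*_t$, and Section~\ref{s.lower} completes the proof of Theorem~\ref{t.main}. Corollary~\ref{c.ldp} and Theorem~\ref{t.nonconvex} are proved in Section~\ref{s.ldp}.

\section{The shape theorem at complex energies}\label{s.shape}

In this section we study
\[
m(x,y)=m(x,y;z):=-\log|G(x,y;z)|,
\]
which is symmetric in $x,y$ and at least $\log\Im z$. It need not satisfy the triangle inequality, but it nearly does so once the potential at the middle point is resampled.

\subsection{Resampling}
Let $S\subset\Zd$ be finite. We write $\E_S$ for integration over $V_S=(V(u))_{u\in S}$, and $\inf_S$, $\sup_S$ for the extrema over $V_S\in[-\lambda,\lambda]^S$. The rest of the potential is held fixed. Let $G^0$ be the Green function obtained by setting $V_S=0$, and view $V_S$ as a diagonal matrix. With $D:=\det(1+V_SG^0_{SS})$, the resolvent identity gives
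\begin{equation}\label{e.det}
D\,G(x,y)=\det\begin{pmatrix}G^0(x,y)&G^0(x,S)\\V_SG^0(S,y)&1+V_SG^0_{SS}\end{pmatrix}.
\end{equation}
Thus $D$ and $DG(x,y)$ are \emph{multi-affine} in $V_S$, that is, affine in each variable. Since $(1+V_SG^0_{SS})^{-1}=1-V_SG_{SS}$, we have
\begin{equation}\label{e.D}
|D|^{\pm1}\le(1+\lambda/\Im z)^{|S|}.
\end{equation}
The coefficients of a complex multi-affine polynomial $P$ are bounded by $C^{|S|}\sup_S|P|$, and
\begin{equation}\label{e.poly}
\E_S|P|^{-1/2}\le C^{|S|}\big(\sup\nolimits_S|P|\big)^{-1/2}.
\end{equation}
For $P=a+bV(u)$, this follows from~\eqref{e.hyp} by considering separately $|a|\ge2\lambda|b|$ and $|a|<2\lambda|b|$. In general, integrate one variable at a time and replace it by the corresponding coordinate of a maximizer of $|P|$.

\begin{lem}\label{l.resample}
Let $\Im z\ge\eta>0$. There is $C$, depending only on $d$, $\eta$ and the law of $V(0)$, such that the following hold.
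\begin{enumerate}
\item[(a)] $\E_Se^{m(x,y)/2}\le C^{|S|}\exp\big(\frac12\inf_Sm(x,y)\big)$ and $\E_Sm(x,y)\le\inf_Sm(x,y)+C|S|$.
\item[(b)] $\inf_{\{u\}}m(x,y)\le m(x,u)+m(u,y)+C$. Hence, for $u\in S$,
\[
\E_Sm(x,y)\le\E_Sm(x,u)+\E_Sm(u,y)+C.
\]
\item[(c)] If $S$ contains a shortest lattice path from $x$ to $y$ and all of its neighbors, then $\E_Sm(x,y)\le C(|x-y|+1)\log(2+|z|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from~\eqref{e.det}--\eqref{e.poly} and Jensen's inequality.

For (b), change $V(u)$ within $[-\lambda,\lambda]$ by an amount $w$ with $|w|=\lambda$. This changes $G(x,y)$ by $-wG(x,u)G(u,y)/(1+wG(u,u))$. So either the old or the new value of $|G(x,y)|$ is at least $c|G(x,u)G(u,y)|$. The second assertion follows from (a) for the set $\{u\}$.

By (b), it suffices to prove (c) for $|x-y|\le1$. The resolvent of any self-adjoint operator of norm at most $K$ has imaginary part at least $\kappa:=\eta(K+|z|)^{-2}$. This settles the case $x=y$. If $|x-y|=1$, let $T$ be the set of neighbors of $x$ other than $y$. The top coefficient of the polynomial~\eqref{e.det} for $T$ is $\det(G^0_{TT})\,G^T(x,y)$, where $G^T$ is the Green function of $H$ restricted to $\Zd\setminus T$. In that graph $y$ is the only neighbor of $x$, so
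\[
G^T(x,y)=-\frac{G^T(y,y)}{V(x)-z}.
\]
The coefficient therefore has modulus at least $\kappa^{2d}/(\lambda+|z|)$. Now use~\eqref{e.D} and (a).
\end{proof}

By Markov's inequality, for $z$ in a compact subset of $\C_+$ and $s\ge0$,
\begin{align}
\P\big[m(x,y)>m(x,u)+m(u,y)+s\big]&\le Ce^{-s/2},\label{e.tri}\\
\P\big[m(x,y)>C(|x-y|+1)+s\big]&\le e^{-s/2}.\label{e.crude}
\end{align}

\begin{lem}\label{l.norm}
For $z\in\C_+$, the limit $\gamma_z$ exists and extends to a norm on $\Rd$ which is invariant under permutations and sign changes of the coordinates. For $\Im z\ge\eta$,
\begin{equation}\label{e.gbounds}
|x|\log\Big(1+\frac{\delta(z)}{4d}\Big)\le\gamma_z(x)\le C_\eta|x|\log(2+|z|).
\end{equation}
Moreover, $L^{-1}\max_{x,y\in\square_L(0)}|m(x,y;z)-\gamma_z(y-x)|\to0$ in probability as $L\to\infty$.
\end{lem}

\begin{proof}
Let $a(x):=\E m(0,x)$. By Lemma~\ref{l.resample}(b), $a+C$ is subadditive. Hence
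\begin{equation}\label{e.fekete}
\gamma_z(x)=\lim_{n\to\infty}\frac{a(nx)}n=\inf_{n\ge1}\frac{a(nx)+C}n,
\end{equation}
and $\gamma_z$ is homogeneous and subadditive. It inherits the symmetries of the model. The bounds~\eqref{e.gbounds} come from~\eqref{e.CT} and Lemma~\ref{l.resample}(c).

We next argue as in the almost subadditive ergodic theorem~\cite{De}. Fix $x\ne0$ and $b\geq1$, and split $m(0,nx)$ successively at $bx,2bx,\dots$. By~\eqref{e.tri}, the positive part of each error has expectation at most $C$. The ergodic theorem gives
\[
\limsup_{n\to\infty}\E\Big(\frac{m(0,nx)}n-\frac{a(bx)}b\Big)_+\le\frac Cb .
\]
Thus $\E(m(0,nx)/n-\gamma_z(x))_+\to0$. As the means converge, $m(0,nx)/n\to\gamma_z(x)$ in $L^1$.

With probability tending to one, none of the events in~\eqref{e.tri} and~\eqref{e.crude} occurs for $s=\log^2L$ and points of $\square_{2L}(0)$. Moving $x$ and $y$ to nearest points of the grid $\lfloor\theta L\rfloor\Zd$ then changes $m(x,y)$ by at most $C\theta L+C\log^2L$. For fixed $\theta\in(0,1)$ the number of pairs of grid points is bounded, and the $L^1$ convergence applies to each pair by stationarity. Letting $\theta\to0$ completes the proof.
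\end{proof}

\subsection{Uniformity in the energy}
For $d\ge2$ the function $G(x,y;\cdot)$ may have zeros in $\C_+$. To control them we need a deviation estimate whose exponent is \emph{linear} in the size of the deviation.

\begin{lem}\label{l.dev}
The map $(z,x)\mapsto\gamma_z(x)$ is continuous, and it is superharmonic in $z$. For every compact $\cK\subset\C_+$ and $\ep\in(0,1)$, there is $c>0$ such that, for large $n$,
\begin{align}
\P\big[\exists z\in\cK,\ \exists|y|\le n:\ m(0,y;z)<\gamma_z(y)-\ep n\big]&\le e^{-cn},\label{e.dev1}\\
\sup_{z\in\cK,\ |y|\le n}\P\big[m(0,y;z)>\gamma_z(y)+\ep n\big]&\le e^{-cn}.\label{e.dev2}
\end{align}
If $d\ge2$, then~\eqref{e.dev2} holds with $c=\ep/4$.
\end{lem}

\begin{proof}
Fix $z_0\in\C_+$ and write $\gamma=\gamma_{z_0}$. We choose $\theta$ small, then $p$ small, then $L\ge2/\theta$ large, and finally $n$ large. The constants $C,C_0$ do not depend on these four parameters.

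\emph{Step 1.} We define good sites. Let $\cO$ be a small closed disc about $z_0$. Call $x$ \emph{good} if
\[
|m(u,u';z)-\gamma(u'-u)|\le\theta L\qquad\mbox{for all }u,u'\in\square_{5L}(x),\ z\in\cO,
\]
and this stays true after any change of the potential, within $[-\lambda,\lambda]$, outside $\square_{C_0L}(x)$. Otherwise $x$ is \emph{bad}. This property depends only on the potential in $\square_{C_0L}(x)$.

By Lemma~\ref{l.norm}, with probability tending to one the inequality holds at $z_0$ with $\theta/2$ in place of $\theta$. In that case $|G(u,u';z_0)|\ge e^{-CL}$. By~\eqref{e.CT} and the resolvent identity, the allowed changes of $V$ and $z$ move $G(u,u')$ by at most $Ce^{-c(C_0-5)L}+C|z-z_0|$. We can thus fix $C_0$, and then choose $L$ and $\cO$, so that $\P[x\mbox{ is bad}]\le p$. By finite range of dependence, if the points of a finite set $X$ are at mutual distance at least $L/3$, then
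\begin{equation}\label{e.count}
\P[\mbox{at least $j$ points of $X$ are bad}]\le2^{|X|}p^{j/C}.
\end{equation}

\emph{Step 2.} We show that, outside an event of exponentially small probability,
\begin{equation}\label{e.loc1}
m(0,y;z)\ge\gamma(y)-C\theta n\qquad\mbox{for all }z\in\cO,\ |y|\le n.
\end{equation}
We may suppose that $m(0,y)\le\gamma(y)$. If $y\notin\square_L(x)$, apply $(H-z)^{-1}$ to the identity
\[
(H-z)\big(1_{\square_L(x)}G(\cdot,y)\big)=\big[H,1_{\square_L(x)}\big]G(\cdot,y).
\]
This yields neighbors $u,u'$, each at $\ell^\infty$ distance $L$ or $L+1$ from $x$, such that
\[
m(x,y)\ge m(x,u)+m(u',y)-C\log L.
\]
Iterate $x\mapsto u'$ from $x_0=0$ until reaching a point $x_N\in\square_L(y)$. By~\eqref{e.CT}, each step lowers $m(x_i,y)$ by at least $L/C$. So $N\le N_0:=\lceil Cn/L\rceil$.

Tile $\Zd$ by the cells $x+[0,L)^d$, $x\in L\Zd$, and call a cell bad if its corner $x$ is bad. At most $C^{N_0}$ sequences of cells can be visited. By~\eqref{e.count} with $p$ small, outside an event of probability $e^{-N_0}$ each such sequence contains at most $\theta N_0$ distinct bad cells.

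Put $g_i:=m(x_i,y)-\gamma(y-x_i)$. If the cell of $x_i$ is good, then $g_i\ge g_{i+1}-2\theta L$. If it is bad and is visited for the last time at step $j$, then $g_i\ge g_{\min(j+1,N)}-CL$. Since $g_N\ge-CL$, we obtain $g_0\ge-C\theta n$.

\emph{Step 3.} We show that, for $z\in\cO$, $|y|\le n$ and $s\ge0$,
\begin{equation}\label{e.loc2}
\P\big[m(0,y;z)>\gamma(y)+C\theta n+s\big]\le e^{-s/2}+e^{-c_*n},
\end{equation}
where $c_*>0$, and $c_*=1$ if $d\ge2$. By~\eqref{e.crude}, we may suppose that $|y|\ge\theta n$. Now let $N:=\lceil|y|_\infty/L\rceil$ and $x_j:=\lfloor jy/N\rfloor$. Call a shift $b\in\Zd$ \emph{usable} if
\[
\mathcal B:=\{0\le j<N:\ x_j+b\mbox{ is bad}\}
\]
has at most $\theta N$ elements. By~\eqref{e.count}, a given shift is unusable with probability at most $e^{-N}\le e^{-\theta n/(dL)}$.

If $d=1$ we consider only $b=0$. If $d\ge2$, fix a largest coordinate of $y$, and consider $\lceil dL/\theta\rceil$ shifts spaced $\lceil10C_0L\rceil$ apart along a different coordinate axis. The corresponding events depend on disjoint parts of the potential. So all of these shifts are unusable with probability at most $e^{-n}$.

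Suppose that $b$ is usable. Take shortest lattice paths from $0$ to $b$, from $y+b$ to $y$, and from $x_j+b$ to $x_{j+1}+b$ for each $j\in\mathcal B$. Let $S=S(b,\mathcal B)$ consist of these paths, their neighbors, and all the points $x_j+b$. Then $|S|\le C\theta n$.

For $j\notin\mathcal B$, apply Lemma~\ref{l.resample}(a) to $T_j:=S\cap\square_{C_0L}(x_j+b)$. The infimum over $V_{T_j}$ is at most the value at the actual $V_{T_j}$. Goodness controls this value whatever the potential on $S\setminus T_j$. Hence
\[
\E_Sm(x_j+b,x_{j+1}+b)\le\gamma(x_{j+1}-x_j)+\theta L+C|T_j|.
\]
We have $\sum_j|T_j|\le C|S|$ and $\sum_j\gamma(x_{j+1}-x_j)\le\gamma(y)+CN$. Estimate the other pieces by Lemma~\ref{l.resample}(c) and add up by Lemma~\ref{l.resample}(b). The result is
\[
\inf\nolimits_Sm(0,y)\le\E_Sm(0,y)\le\gamma(y)+C\theta n.
\]
The set $S$ is random, but it belongs to a deterministic family of at most $e^{C\theta n}$ sets. By Lemma~\ref{l.resample}(a) and a union bound, with probability at least $1-e^{-s/2}$ every set in the family satisfies $m(0,y)\le\inf_Sm(0,y)+C\theta n+s$. This proves~\eqref{e.loc2}.

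\emph{Step 4.} Comparing~\eqref{e.loc1} and~\eqref{e.loc2} with Lemma~\ref{l.norm} gives $|\gamma_z(x)-\gamma(x)|\le C\theta|x|$ for $z\in\cO$. This proves continuity. To get~\eqref{e.dev1} and~\eqref{e.dev2}, take $\theta$ small and $s=3\ep n/4$, and cover $\cK$ by finitely many discs $\cO$. Finally, the functions $z\mapsto n^{-1}\E m(0,nx;z)$ are locally uniformly bounded and satisfy the super-mean value inequality, which passes to the limit.
\end{proof}

\begin{prop}[The shape theorem]\label{p.shape}
Almost surely, the following hold as $n\to\infty$, for all $R$ and $q$, uniformly over lattice points of norm at most $Rn$ and locally uniformly in $z\in\C_+$.
\begin{enumerate}
\item[(a)] $\log|G(x,y;z)|\le-\gamma_z(y-x)+o(n)$.
\item[(b)] If $F(z)=\prod_{i=1}^qG(x_i,y_i;z)$, then
\[
\log\max_{0\le r\le40q}|F^{(r)}(z)|=-\sum_{i=1}^q\gamma_z(y_i-x_i)+o(n).
\]
\end{enumerate}
\end{prop}

\begin{proof}
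Part (a) follows from~\eqref{e.dev1}, stationarity and the Borel--Cantelli lemma. With Cauchy's estimates and the continuity of $\gamma$, it gives the upper bound in (b).

Let $d\ge2$ and $\ep>0$. A compact subset of $\C_+$ has an $e^{-\ep n/10}$-net with at most $Ce^{\ep n/5}$ points. By~\eqref{e.dev2} with $c=\ep/4$, almost surely for large $n$ we have $m(x,y;z')\le\gamma_{z'}(y-x)+\ep n$ for all net points $z'$ and all $|x|,|y|\le Rn$. Denote the sum in (b) by $\Phi(z)$, and let $z'$ be a net point closest to $z$. For large $n$,
\[
|F(z')|\ge e^{-\Phi(z)-2q\ep n},
\]
while $|F|\le e^{-\Phi(z)+q\ep n}$ on a disc about $z$ whose radius does not depend on $n$. So the Taylor polynomial of $F$ at $z$ of degree $40q$ approximates $F(z')$ to within $Ce^{-\Phi(z)-3q\ep n}$. One of its coefficients must then be at least $ce^{-\Phi(z)-2q\ep n}$. As $\ep$ is arbitrary, (b) follows.

If $d=1$, then $\pm G(x,y;z)$ is a product of diagonal Green functions of $H$ and its restrictions to half-lines, and so has no zeros in $\C_+$. The functions $m(x,y;\cdot)/n$ are thus harmonic and locally bounded below. By~\eqref{e.dev1} and~\eqref{e.dev2} on a countable dense set of energies, and Harnack's inequality, $m(x,y;z)=\gamma_z(y-x)+o(n)$ locally uniformly. So (b) holds already with $r=0$.
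\end{proof}

\section{The rate function and the upper bound}\label{s.rate}

We now collect the properties of $J$. Write $f_{v,\tau}(z):=\gamma_z(v)-\tau\Im z$, which is continuous and superharmonic in $\C_+$.

\begin{lem}\label{l.J}
The function $J$ is finite, continuous, positively homogeneous in $(v,\tau)$ and nonincreasing in $\tau$. In particular, $J(wv,\tau)\ge wJ(v,\tau)$ for $w\ge1$. Moreover:
\begin{enumerate}
\item[(a)] $J(v,\tau)\ge\sup_{h>0}\big(|v|\log(1+h/4d)-\tau h\big)\ge0$, and $J(0,\tau)=0$.
\item[(b)] For every $E\in\R$ and $\eta>0$,
\[
J(v,\tau)\le\max\Big\{\gamma_{E+i\eta}(v),\ \sup_{h\ge\eta}f_{v,\tau}(E+ih)\Big\}.
\]
\item[(c)] Let $v\ne0$, let $R$ be large depending on $(v,\tau)$, and let $z_\pm:=\pm R+i\eta$ with $0<\eta\le1$. Then $f_{v,\tau}(z_\pm)\ge J(v,\tau)+1$, and $J(v,\tau)$ is the supremum of $\min_\Gamma f_{v,\tau}$ over polygonal paths $\Gamma\subset\C_+$ from $z_-$ to $z_+$.
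\end{enumerate}
\end{lem}

\begin{proof}
Homogeneity and monotonicity are clear, and (a) follows from~\eqref{e.gbounds} by using horizontal lines.

For (b), let $v\neq0$ and $\ep>0$. The component of $\{z:\gamma_z(v)<\gamma_{E+i\eta}(v)+\ep\}$ containing $E+i\eta$ is bounded, by~\eqref{e.gbounds}. By the minimum principle, it comes arbitrarily close to $\R$. Every contour therefore meets either this component or the vertical half-line above $E+i\eta$. This proves (b). Together with~\eqref{e.gbounds}, it shows that $J$ is finite, locally bounded, and continuous at $v=0$.

Now let $v\ne0$ and write $f=f_{v,\tau}$. For large $R$, \eqref{e.gbounds} gives
\begin{equation}\label{e.valley}
f\ge J(v,\tau)+1\qquad\mbox{on }\{|\Re z|\ge R,\ 0<\Im z\le1\}.
\end{equation}
A path from $z_-$ to $z_+$ can be prolonged within this set to a contour. Conversely, the ends of a contour can be joined to this set by distant vertical segments, on which $f$ is large. This proves (c).

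To prove continuity in $\tau$, we show that contours of controlled height are nearly optimal. Let $\tau$ range over a compact interval, and let $\Gamma$ be a contour with $a:=\inf_\Gamma f\ge-1$. Choose a subarc $\Gamma'$ which crosses the strip $|\Re z|\le3R$ and stays inside it. By~\eqref{e.gbounds}, its height is at most $Y:=C\log R$.

Let $z_1$ be a point of the line $\Re z=2R$ with $\Im z_1>1$ which lies below all points of $\Gamma'$ on that line. Let $\cW$ be the component of $\{R<\Re z<3R,\ \Im z>1\}\setminus\Gamma'$ containing $z_1$. It lies in $\{\Im z\le Y\}$, because $\Gamma'$ crosses the strip. The superharmonic function
\[
f(z)+\frac{|a|+\tau Y}{R^2}\Big(\Re\big((z-2R)^2\big)+Y^2\Big)
\]
is at least $a$ on $\partial\cW$. Hence $f(z_1)\ge a-CR^{-2}\log^3R$. The same holds on the line $\Re z=-2R$. We may thus join $\Gamma'$ to the set in~\eqref{e.valley} along these two lines, and obtain a contour of height at most $Y$. It follows that
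\[
J(v,\tau')\ge J(v,\tau)-CR^{-2}\log^3R-C|\tau-\tau'|\log R
\]
for all large $R$. So $J$ is continuous in $\tau$.

Finally, the symmetries of the norm give $|x|_\infty\gamma_z(e_1)\le\gamma_z(x)\le|x|\gamma_z(e_1)$. If $v'$ is close to $v\neq0$, then $\gamma_z(v')/\gamma_z(v)$ is therefore close to $1$, uniformly in $z$. Joint continuity now follows from homogeneity.
\end{proof}

From here on, $n$ tends to infinity along an arbitrary sequence of integers.

\begin{prop}\label{p.upper}
On the event of Proposition~\ref{p.shape}, if $y_n/n\to v$ and $\tau>0$, then
\[
\limsup_{n\to\infty}\frac1n\log\psi^*_{\tau n}(y_n)\le-J(v,\tau).
\]
\end{prop}

\begin{proof}
We may suppose that $v\ne0$. Take a path $\Gamma$ as in Lemma~\ref{l.J}(c), and close it by segments through $R-iR$ and $-R-iR$. The resulting curve winds once around the spectrum, so
\[
|\psi_s(y_n)|=\frac1{2\pi}\left|\oint G(0,y_n;z)e^{-isz}\,dz\right|.
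\]
Let $0\le s\le\tau n$. On $\Gamma$ the integrand is at most $\exp(-n\min_\Gamma f_{v,\tau}+o(n))$. On the added segments it is at most $e^{-nJ(v,\tau)}$ if $R$ is large, by~\eqref{e.CT}. Now optimize over $\Gamma$.
\end{proof}

\section{Contour integrals with holomorphic multipliers}\label{s.contour}

The amplitude $\psi_t(y)$ is not a rational function of bounded degree in $V(u)$, so~\eqref{e.poly} does not apply to it. We replace it by a seminorm of $G(0,y;\cdot)$ which is insensitive to the denominator $D$.

Fix rational numbers $\tau,B>0$, $R>K$ and $\eta\in(0,1]$. Fix also an open rectangle $\Omega\Subset\C_+$ with rational corners which contains $[-R,R]+i[\eta,R]$. With $z_\pm=\pm R+i\eta$, define, for $g$ bounded and holomorphic in $\Omega$,
\[
\Lambda_n(g):=\int_{z_-}^{z_+}g(z)e^{-i\tau nz}\,dz,\qquad \cN_n(g):=\sup_a|\Lambda_n(ag)|.
\]
The supremum is over the holomorphic functions $a$ in $\Omega$ such that
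\begin{equation}\label{e.mult}
|a|\le1\ \mbox{ in }\Omega,\qquad|a|\le e^{-Bn}\ \mbox{ in }\Omega\cap\{|z|\ge R\}.
\end{equation}
Then $\cN_n$ is a seminorm, and $\cN_n(bg)\le\sup_\Omega|b|\;\cN_n(g)$ for holomorphic $b$.

\begin{lem}\label{l.convert}
For every potential and every $y$, with $T:=\tau n$,
\[
\cN_n\big(G(0,y;\cdot)\big)\le2RTe^{\eta T}\psi_T^*(y)+4R\eta^{-1}e^{-Bn}.
\]
\end{lem}

\begin{proof}
Since $(H-z)^{-1}=i\int_0^\infty e^{-is(H-z)}\,ds$, we have
\[
G(0,y;z)e^{-iTz}=i\int_0^Te^{i(s-T)z}\psi_s(y)\,ds+\big((H-z)^{-1}\psi_T\big)(y).
\]
Multiply by $a$. Integrate the first term along the bottom side of $[-R,R]+i[\eta,R]$. Integrate the second, which is bounded by $1/\eta$, along the other three sides, where $|z|\ge R$.
\end{proof}

Let $\partial_u$ denote the derivative with respect to $V(u)$.

\begin{lem}\label{l.dominate}
Almost surely, for every choice of the above parameters, all $q,R_1\in\mathbb N$ and all large $n$,
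\[
\cN_n\big(\partial_{u_1}\cdots\partial_{u_q}G(0,y;\cdot)\big)\le e^{\sqrt n}\,\cN_n\big(G(0,y;\cdot)\big)\qquad\mbox{whenever }|y|,|u_1|,\dots,|u_q|\le R_1n.
\]
\end{lem}

\begin{proof}
Let $S=\{u_1,\dots,u_q\}$ and $G=G(0,y;\cdot)$. By~\eqref{e.det},
\[
DG=\sum_{A\subseteq S}P_A\prod_{u\in A}V(u),
\]
where the $P_A$ are holomorphic and do not depend on $V_S$. Let $M:=\max_A\cN_n(P_A)$. By~\eqref{e.D}, the derivatives of $1/D$ with respect to $V_S$ of order at most $q$ are bounded in $\Omega$. Hence $\cN_n(\partial_{u_1}\cdots\partial_{u_q}G)\le CM$.

Given the potential off $S$, choose $a$ as in~\eqref{e.mult} so that the multi-affine polynomial $V_S\mapsto\Lambda_n(aDG)$ has a coefficient of modulus at least $M/2$. At every $V_S$, this polynomial is bounded by $C\cN_n(G)$. By~\eqref{e.poly}, we get $\E_S\,\cN_n(G)^{-1/2}\le CM^{-1/2}$ if $M>0$. So the inequality of the lemma fails with probability at most $Ce^{-\sqrt n/2}$. There are polynomially many choices of the points and countably many choices of the parameters, and the Borel--Cantelli lemma applies.
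\end{proof}

\section{The lower bound: the proof of Theorem~\ref{t.main}}\label{s.lower}

The rest of the proof is deterministic. We fix a potential for which the conclusions of Proposition~\ref{p.shape} and Lemma~\ref{l.dominate} hold. We also fix $v\ne0$, and write $\gamma(z):=\gamma_z(v)$.

\subsection{Holomorphic functions of a given weight}
Consider sequences of functions $g=g_n$ on a neighborhood of $\overline\Omega$. The neighborhood does not depend on $n$, but may shrink finitely many times in the course of the argument. We say that $g$ has \emph{weight} $w\in\R$ if, uniformly on this neighborhood,
\[
|g_n(z)|\le\exp\big(-nw\gamma(z)+o(n)\big).
\]
Weights add under multiplication. The derivative of a holomorphic sequence of weight $w$ has weight $w$, by Cauchy's estimate on discs of radius $1/n$ and the continuity of $\gamma$.

We use H\"ormander's theorem~\cite[Theorem 4.4.2]{H2} in the following form. If $U\subset\C$ is open and bounded and $\phi$ is subharmonic in $U$, then the equation $\db r=g$ has a solution with
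\[
\int_U|r|^2e^{-\phi}\le C_U\int_U|g|^2e^{-\phi},
\]
whenever the right side is finite. The constant $C_U$ does not depend on $\phi$.

\begin{lem}\label{l.dbar}
If $g$ is smooth and has weight $w\ge0$, then $\db r=g$ has a smooth solution of weight $w$.
\end{lem}

\begin{proof}
Apply the theorem with $\phi=-2nw\gamma$, which is subharmonic by Lemma~\ref{l.dev}. The right side is at most $e^{o(n)}$, and $r$ is smooth by ellipticity. The Cauchy--Pompeiu formula on the disc $\Delta$ of radius $1/n$ about $z$ gives $|r(z)|\le Cn\|r\|_{L^2(\Delta)}+C\sup_\Delta|g|$, which is the required bound.
\end{proof}

The next lemma says that the mountain pass bound is sharp among all holomorphic functions of a given weight.

\begin{lem}\label{l.peak}
Let $w>0$ and $0<\ep<1/2$, and let $R$ be so large that Lemma~\ref{l.J}(c) applies to $(wv,\tau)$. There is a holomorphic sequence $h$ of weight $w$ such that
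\[
\Lambda_n(h)=(1+o(1))\,e^{-n(J(wv,\tau)+\ep)}.
\]
\end{lem}

\begin{proof}
Write $f=f_{wv,\tau}$ and $J_w=J(wv,\tau)$. By Lemma~\ref{l.J}(c), the points $z_\pm$ lie in different components of the open set $\{f>J_w\}$. On the component of $z_+$, take a continuous function of $f$ which is $0$ where $f\le J_w+\ep/3$ and $1$ where $f\ge J_w+2\ep/3$. Extend it by zero and mollify. This gives a smooth $\chi$ near $\overline\Omega$, independent of $n$, with
\[
\chi(z_+)=1,\qquad\chi(z_-)=0,\qquad\nabla\chi=0\ \mbox{ on }\{f>J_w+\ep\}.
\]
Put $A_n:=e^{-n(J_w+\ep)}$. Then $A_ne^{i\tau nz}\db\chi$ has weight $w$, so it equals $\db r$ for some $r$ of weight $w$. The function
\[
g:=A_n\chi-re^{-i\tau nz}
\]
is holomorphic. On the disc of radius $1/n$ about $z$, the function $\chi$ is constant unless $f\le J_w+\ep$ somewhere in the disc. In either case $|g-A_n\chi(z)|\le e^{-nf(z)+o(n)}$ on this disc. By Cauchy's estimate, $h:=e^{i\tau nz}g'$ has weight $w$. Since $f(z_\pm)\ge J_w+1$, we have $\Lambda_n(h)=g(z_+)-g(z_-)=(1+o(1))A_n$.
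\end{proof}

\begin{lem}[Division]\label{l.divide}
Let $\alpha>0$, and let $g_0,\dots,g_M$ be holomorphic sequences with $\max_j|g_j|=e^{-n\alpha\gamma+o(n)}$ uniformly. Every holomorphic $h$ of weight $w\ge2\alpha$ can be written as $h=\sum_ja_jg_j$, where the $a_j$ are holomorphic of weight $w-\alpha$.
\end{lem}

\begin{proof}
Let $\varphi_j:=\overline{g_j}/\sum_i|g_i|^2$. Then $\varphi_j$ and $\db\varphi_j$ have weight $-\alpha$, and
\[
\sum_jg_j\varphi_j=1,\qquad\sum_jg_j\db\varphi_j=0.
\]
By Lemma~\ref{l.dbar}, there are $b_{ij}$ of weight $w-2\alpha$ with $\db b_{ij}=h\varphi_i\db\varphi_j$. Set
\[
a_i:=h\varphi_i+\sum_j(b_{ij}-b_{ji})g_j.
\]
The two identities give $\db a_i=0$, and antisymmetry gives $\sum_ia_ig_i=h$.
\end{proof}

\subsection{Chains of Green functions}
After relabeling and reflecting the coordinates, we may suppose that $v_1=|v|_\infty$. For a \emph{chain} $\xi=(\xi_0,\dots,\xi_q)$ of lattice points, let
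\[
G[\xi]:=\prod_{i=1}^qG(\xi_{i-1},\xi_i;\cdot),\qquad b(\xi):=\sum_{i=1}^q\big((\xi_{i-1}-\xi_i)\cdot e_1\big)_+ .
\]
Thus $b(\xi)$ is the total distance by which the chain moves backward in the first coordinate. Such motion is exponentially costly at all energies simultaneously.

\begin{lem}\label{l.back}
Let $x=O(n)$ and $x'-x=\alpha nv+o(n)$, where $\alpha>0$, and fix $q$ and $\kappa\ge0$. Consider a sum of terms $G[\xi]$, with bounded coefficients, over chains from $x$ to $x'$ which have at most $q$ steps and satisfy $b(\xi)\ge\kappa n-o(n)$. This sum has weight $\alpha+2\kappa/|v|$.
\end{lem}

\begin{proof}
For each $z$, choose $p$ in the dual unit ball of $\gamma_z$ with $p\cdot v=\gamma(z)$. This ball is invariant under permutations and sign changes. By rearrangement, we may therefore suppose that $p_1=|p|_\infty$, and then $p_1\ge\gamma(z)/|v|$. Using both $p$ and its reflection in the first coordinate, we get $\gamma_z(y)\ge p\cdot y+2p_1(-y_1)_+$ for all $y$. Hence
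\[
\sum_i\gamma_z(\xi_i-\xi_{i-1})\ge\Big(\alpha n+\frac{2b(\xi)}{|v|}\Big)\gamma(z)-o(n).
\]
Proposition~\ref{p.shape}(a) now handles the polynomially many chains contained in the ball of radius $R_1n$. By~\eqref{e.CT}, the others contribute at most $Ce^{-cR_1n}$, which is negligible if $R_1$ is large.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{p.lower}
If $y_n/n\to v\ne0$ and $\tau>0$ is rational, then
\[
\liminf_{n\to\infty}\frac1n\log\psi^*_{\tau n}(y_n)\ge-J(v,\tau).
\]
\end{prop}

\begin{proof}
We may assume that $J(v,\tau)>0$. Otherwise, Lemma~\ref{l.J} provides rational $\tau'<\tau$ for which $J(v,\tau')$ is positive and arbitrarily small, and $\psi^*_{\tau n}\ge\psi^*_{\tau'n}$.

\emph{Step 1.} We choose the parameters. Fix an integer $k\ge2$ and set $N:=40k$. Define $\sigma$, $\sigma'$, $\ell$ and $w$ by
\[
\sigma'=(k-1)\sigma=\frac1{k(N+1)},\qquad k\ell+\sigma'=1,\qquad w:=(k+1)\ell+(N+1)\sigma'.
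\]
Then $\sigma\le\ell$, $w\ge2(N+1)\sigma'$, and $w-1=\ell+N\sigma'\in(0,2/k]$.

Put $w':=w+\sigma/d$ and $J_w:=J(wv,\tau)>0$. Since $J(w'v,\tau)\ge(w'/w)J_w$, every sufficiently small $\ep>0$ satisfies $J(w'v,\tau)>J_w+2\ep$. Fix such an $\ep<1/2$, and rational $B>J_w+1$ and $\eta\in(0,1]$. Take a rational $R$ so large that Lemma~\ref{l.J}(c) applies to $wv$ and $w'v$, and
\begin{equation}\label{e.R}
(w-1)\gamma(z)\ge B\qquad\mbox{for }|z|\ge R.
\end{equation}
Choose a path $\Gamma$ from $z_-$ to $z_+$ on which $f_{w'v,\tau}\ge J_w+2\ep$. Finally, choose $\Omega$ as in Section~\ref{s.contour}, containing $\Gamma$.

\emph{Step 2.} We extract products from the derivatives of $G(0,y_n)$. Divide the segment from $0$ to $y_n$ into $k$ long pieces separated by $k-1$ short ones. That is, choose lattice points $0=x_0,x_1,\dots,x_{2k-1}=y_n$ with
\[
x_{2j-1}-x_{2j-2}=\ell nv+o(n),\qquad x_{2j}-x_{2j-1}=\sigma nv+o(n).
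\]
Let $F_j:=G(x_{2j-2},x_{2j-1};\cdot)$. The hyperplanes normal to $e_1$ through the midpoints of the short pieces cut $\Zd$ into slabs $\Sigma_1,\dots,\Sigma_k$, the outer two being half-spaces. For small $\zeta\in\C^k$, let $G_\zeta$ be the kernel of $(H-z-\sum_j\zeta_j1_{\Sigma_j})^{-1}$, and define
\[
\cD(\zeta):=\partial_{x_1}\cdots\partial_{x_{2k-2}}G_\zeta(0,y_n),\qquad\Pi(\zeta):=\prod_{j=1}^{k-1}G_\zeta(x_{2j-1},x_{2j}).
\]
Define $\cE(\zeta)$ by
\begin{equation}\label{e.factor}
\Pi(\zeta)\prod_{j=1}^kF_j(z+\zeta_j)=\cD(\zeta)+\cE(\zeta).
\end{equation}
A subscript $\beta$ will denote the Taylor coefficient of $\zeta^\beta$, which is a holomorphic function of $z$. We claim that, for $|\beta|\le N$,
\begin{equation}\label{e.weights}
\Pi_\beta\mbox{ has weight }\sigma',\qquad\cE_\beta\mbox{ has weight }1+\sigma/d.
\end{equation}

The Neumann series expresses $G_\zeta(x,x')$ as a sum over chains from $x$ to $x'$, in which each inserted point of $\Sigma_j$ carries a factor $\zeta_j$. Lemma~\ref{l.back} with $\kappa=0$ gives the first claim. Since $\partial_uG_\zeta(x,x')=-G_\zeta(x,u)G_\zeta(u,x')$, the function $\cD(\zeta)$ is a sum of the same kind, over chains from $0$ to $y_n$ which pass through $x_1,\dots,x_{2k-2}$ in any order. On the left side of~\eqref{e.factor} these points appear in their natural order, and each point inserted in the $j$th long piece carries the factor $\zeta_j$ wherever it lies.

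The terms in which the order is natural, and all points inserted in the $j$th long piece lie in $\Sigma_j$ for each $j$, are thus the same in both expansions. Every other chain has $b(\xi)\ge\frac12\sigma v_1n-o(n)$. As $v_1\ge|v|/d$, Lemma~\ref{l.back} gives the second claim.

On the other hand, $\partial/\partial\zeta_j$ acts on $G_\zeta$ as $-\sum_{u\in\Sigma_j}\partial_u$. So $\cD_\beta$ is a sum of derivatives of $G(0,y_n)$ of bounded order with respect to the potential. Apply Lemma~\ref{l.dominate} to those whose sites all lie in the ball of radius $R_1n$, and~\eqref{e.CT} to the rest. For large $R_1$ we obtain
\begin{equation}\label{e.Dbeta}
\cN_n(\cD_\beta)\le e^{o(n)}\cN_n\big(G(0,y_n;\cdot)\big)+e^{-Bn}.
\end{equation}

\emph{Step 3.} We clear the factor $\Pi$. Let $Q:=\Pi_0^{N+1}$ and
\[
P(\zeta):=\sum_{i=0}^N\Pi_0^{N-i}\big(\Pi_0-\Pi(\zeta)\big)^i .
\]
Then $P(\zeta)\Pi(\zeta)=Q+O(|\zeta|^{N+1})$, and $P_\beta$ has weight $N\sigma'$ for $|\beta|\le N$. Multiply~\eqref{e.factor} by $P(\zeta)$ and compare coefficients. For $r\in\{0,\dots,40\}^k$, this gives
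\begin{equation}\label{e.products}
Q\prod_{j=1}^k\frac{F_j^{(r_j)}}{r_j!}=\sum_{\beta\le r}P_{r-\beta}\,(\cD_\beta+\cE_\beta).
\end{equation}

\emph{Step 4.} We express a function with a large integral in terms of these products. Let $h$ be the sequence of weight $w$ given by Lemma~\ref{l.peak}. The function $Q$ is a product of a fixed number of Green functions. By Proposition~\ref{p.shape}(b) and Lemma~\ref{l.divide} with $\alpha=(N+1)\sigma'$, we can write $h$ as a finite sum $\sum_ih_iQ^{(i)}$, where each $h_i$ has weight $(k+1)\ell$.

Integrate by parts in $\Lambda_n(h)$ to remove the derivatives from $Q$. This produces a holomorphic $\tilde h$ of weight $(k+1)\ell$ such that $\Lambda_n(h)-\Lambda_n(Q\tilde h)$ consists of boundary terms. These are at most $e^{-n(J_w+1)+o(n)}$, by Lemma~\ref{l.J}(c). Hence
\begin{equation}\label{e.large}
\Lambda_n(Q\tilde h)=(1+o(1))\,e^{-n(J_w+\ep)}.
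\end{equation}

Next apply Lemma~\ref{l.divide} $k$ times, with $\alpha=\ell$ and the families $F_j,F_j',\dots,F_j^{(40)}$ for $j=1,\dots,k$. The weight drops by $\ell$ each time, and is still $2\ell$ before the last division. We obtain $\tilde h=\sum_ra_r\prod_jF_j^{(r_j)}$, with $a_r$ holomorphic of weight $\ell$. By~\eqref{e.products},
\[
Q\tilde h=\sum_{|\beta|\le N}b_\beta\,(\cD_\beta+\cE_\beta),
\]
where the $b_\beta$ are holomorphic of weight $\ell+N\sigma'=w-1$.

\emph{Step 5.} We conclude. By~\eqref{e.weights}, $b_\beta\cE_\beta$ has weight $w'$. Integration along $\Gamma$ gives
\[
|\Lambda_n(b_\beta\cE_\beta)|\le e^{-n(J_w+2\ep)+o(n)},
\]
which is negligible in~\eqref{e.large}. By~\eqref{e.R} and $\gamma\ge0$, each $b_\beta$ satisfies~\eqref{e.mult} up to a constant factor $e^{o(n)}$. So $|\Lambda_n(b_\beta\cD_\beta)|\le e^{o(n)}\cN_n(\cD_\beta)$. Combining~\eqref{e.large},~\eqref{e.Dbeta} and Lemma~\ref{l.convert}, we find
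\[
e^{-n(J_w+\ep)}\le e^{o(n)}\big(e^{\eta\tau n}\psi^*_{\tau n}(y_n)+e^{-Bn}\big).
\]
Since $B>J_w+1$, the lower limit in the proposition is at least $-J(wv,\tau)-\ep-\eta\tau$. Let $\ep,\eta\to0$, then let $k\to\infty$ and use the continuity of $J$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{t.main}}]
By compactness and the continuity of $J$, it suffices to show that $t^{-1}\log\psi_t^*(y)\to-J(v,1)$ along any sequence with $t\to\infty$ and $y/t\to v$. Let $n=\lfloor t\rfloor$. For rational $\tau>1$ and large $t$, we have $\psi_n^*\le\psi_t^*\le\psi^*_{\tau n}$. Propositions~\ref{p.upper} and~\ref{p.lower} therefore settle the case $v\ne0$.

For $v=0$ only the lower bound is needed, and we may pass to a subsequence. If $y$ is constant, then $\psi^*_t(y)\ge\psi^*_1(y)>0$, because $(H^{|y|}\delta_0)(y)$ counts the shortest paths from $0$ to $y$. If $|y|\to\infty$, we may suppose that $y/|y|$ converges. Proposition~\ref{p.lower} with $n=|y|$ then gives $\psi^*_t(y)\ge\psi^*_{|y|}(y)\ge e^{-C|y|}=e^{-o(t)}$.
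\end{proof}

\section{The proofs of the LDP and of nonconvexity}\label{s.ldp}

\begin{proof}[{\bf Proof of Corollary~\ref{c.ldp}}]
Expanding the exponential gives, for all $r,\kappa>0$,
\begin{equation}\label{e.tail}
\big\|1_{\{|\cdot-x|\ge r\}}\,e^{-isH}\delta_x\big\|\le\sum_{j\ge r}\frac{(K|s|)^j}{j!}\le\exp\big(-\kappa r+K|s|e^\kappa\big).
\end{equation}
So $\mu_t$ and $\nu_t$ are exponentially tight. As a ball of radius $Rt$ contains polynomially many sites, both upper bounds follow from Theorem~\ref{t.main}.

Let $v\in U$ and $x=\lfloor tv\rfloor$, and let $s_t\in[0,t]$ be a time at which $\psi_t^*(x)$ is attained. By~\eqref{e.schr} and Theorem~\ref{t.main}, for $0\le s\le t$,
\[
|\partial_s\psi_s(x)|\le K\max_{|x'-x|\le1}\psi_t^*(x')\le e^{o(t)}\psi_t^*(x).
\]
Thus $|\psi_s(x)|\ge\frac12\psi_t^*(x)$ on a subinterval of $[0,t]$ of length $e^{-o(t)}$. This gives $\mu_t(U)\ge e^{-tI(v)-o(t)}$ and proves (i).

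The condition on $v$ in (ii) says that $J(v,\tau)>J(v,1)$ for all $\tau<1$. By Theorem~\ref{t.main}, it forces $s_t/t\to1$. Write $\psi_{s_t}=e^{i(t-s_t)H}\psi_t$ and use~\eqref{e.tail}. For all $\ep,\kappa>0$, we get
\[
\psi_t^*(x)\le\big\|1_{\{|\cdot-x|<\ep t\}}\psi_t\big\|+e^{-\kappa\ep t+o(t)}.
\]
Taking $\ep$ small and then $\kappa$ large yields $\nu_t(U)\ge e^{-tI(v)-o(t)}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{t.nonconvex}}]
If $I$ is convex, then so is $\tau\mapsto J(e_1,\tau)=\frac12\tau I(e_1/\tau)$. We contradict this at strong disorder, by making two groups of energies compete.

\emph{Step 1.} Let $V=W/\kappa$, where $W$ is a fixed potential satisfying~\eqref{e.hyp} and $\kappa\to0$. Put $\Phi_\kappa(z):=\gamma_{z/\kappa}(e_1)+\log\kappa$, so that
\begin{equation}\label{e.scaled}
J(e_1,\kappa\tau)+\log\kappa=\sup_\Gamma\inf_{z\in\Gamma}\big(\Phi_\kappa(z)-\tau\Im z\big).
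\end{equation}
We claim that $\Phi_\kappa(z)\to\Phi(z):=\E\log|W(0)-z|$, locally uniformly in $\C_+$. For $\Im z\ge\eta$ and small $\kappa$, the Green function of $\kappa H$ is a convergent sum over lattice paths:
\[
\tilde G(0,ne_1;z)=\sum_{\omega:0\to ne_1}(-\kappa)^{|\omega|}\prod_{i=0}^{|\omega|}\frac1{W(\omega_i)-z}.
\]
For fixed $n$, this is the term of the straight path times $1+O(\kappa)$, uniformly for $\Im z\ge\eta$. Parts (a) and (b) of Lemma~\ref{l.resample} used only that the hopping term is self-adjoint. So~\eqref{e.fekete} holds for $\kappa H$ with a constant independent of $\kappa$, and
\begin{equation}\label{e.Phiup}
\Phi_\kappa(z)\le(1+1/n)\Phi(z)+C_\eta/n+O(\kappa).
\end{equation}

Conversely, at most $\binom{n+j}j(2d)^j$ paths have length $n+j$, and each visits at least $n$ distinct sites. For $0<\theta<1$ and small $\kappa$, it follows that
\[
\E|\tilde G(0,ne_1;z)|^\theta\le\eta^{-\theta}\big(\kappa^\theta\,\E|W(0)-z|^{-\theta}\big)^n\big(1-2d(\kappa/\eta)^\theta\big)^{-n-1}.
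\]
By Jensen's inequality, $\Phi_\kappa(z)\ge-\theta^{-1}\log\E|W(0)-z|^{-\theta}-o(1)$. The claim follows by letting $\theta\to0$ here and $n\to\infty$ in~\eqref{e.Phiup}. Note also that $\Phi_\kappa(z)\ge\log|z|-C$ for $|z|\ge C$, uniformly in $\kappa\le1$, by~\eqref{e.gbounds}.

\emph{Step 2.} Consider the measure with masses $0.3$, $0.3$ and $0.4$ at $-1$, $1$ and $A$, where $A$ is large. Its logarithmic potential is
\[
\Phi^0(z)=0.3\log|z^2-1|+0.4\log|z-A|.
\]
Take $\tau=sA^2$, with $s>0$ fixed. Near an atom $a$ of mass $\alpha$, as $A\to\infty$,
\[
\Phi^0(a+A^{-2}\zeta)+0.2\log A\to\alpha\log|\zeta|+c_a,\qquad c_{\pm1}=0.3\log2,\quad c_A=0.
\]
At $\zeta=i\alpha/s$, the function $\alpha\log|\zeta|-s\Im\zeta$ attains both its minimum along the horizontal line and its maximum along the positive imaginary axis. Define
\[
\varphi(s):=\min\Big\{0.3\log\frac{0.6}{es},\ 0.4\log\frac{0.4}{es}\Big\}.
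\]
Take a contour of height $\alpha/\tau$ where $|\Re z-a|\le1/2$, for each atom $a$, and of height between $0.3/\tau$ and $0.4/\tau$ elsewhere. On it,
\[
\Phi^0(z)-\tau\Im z\ge\varphi(s)-0.2\log A-o(1).
\]
For the opposite bound, consider the right side of Lemma~\ref{l.J}(b) with $\Phi^0$ in place of $\gamma$. Let $E$ be an atom attaining the minimum in $\varphi(s)$, and let $\eta$ be a small multiple of $A^{-2}$. This expression is then at most $\varphi(s)-0.2\log A+o(1)$.

\emph{Step 3.} The two curves defining $\varphi$ cross with different slopes, so $\varphi$ has a concave corner. Fix three values of $s$ at which convexity strictly fails. Take $A$ large. Then spread each atom uniformly over a short interval to obtain the law of $W(0)$, and finally take $\kappa$ small.

The contours and half-lines of Step 2 stay away from $\R$, so $\Phi$ is uniformly close to $\Phi^0$ on them. By Step 1, $\Phi_\kappa$ is close to $\Phi$ on their bounded parts. The unbounded parts are harmless, by~\eqref{e.Phiup} and the last remark of Step 1. By~\eqref{e.scaled} and Lemma~\ref{l.J}(b), the quantity
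\[
J(e_1,\kappa sA^2)+\log\kappa+0.2\log A
\]
can therefore be made arbitrarily close to $\varphi(s)$ at the three chosen values of $s$. Hence $J(e_1,\cdot)$ is not convex.
\end{proof}

\end{document}
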